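\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ex}{\mathbf E_\omega}
\newcommand{\D}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bS}{\boldsymbol\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

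\begin{document}

\title[Endpoint estimates for multi-parameter rough singular integrals]{Endpoint estimates for multi-parameter rough singular integrals on homogeneous groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint estimate for rough singular integrals on a product of $k$ homogeneous groups. If the angular part $\Omega$ of the kernel belongs to $L(\log L)^k$ and has mean zero in each variable, then the operator is of weak type $L(\log L)^{k-1}$. Neither power of the logarithm can be lowered in general. For $k=1$ this is the theorem of Seeger and Tao. For $k\geq2$ it is new even for bounded $\Omega$ on products of Euclidean spaces. We deduce the same estimate for the rough strong maximal operator. The method also lowers the exponent in the bi-parameter $A_2$ bound of Fan and Li from $14$ to $4$.
\end{abstract}

\maketitle

\section{Introduction}

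Let $\HH=\R^n$ be a homogeneous group in exponential coordinates (see \cite{FS}), with automorphic dilations
\[
t\circ x=(t^{\alpha_1}x_1,\ldots,t^{\alpha_n}x_n),\qquad 0<\alpha_1\leq\cdots\leq\alpha_n,
\]
and homogeneous dimension $\QQ=\sum_i\alpha_i$. We fix a homogeneous norm $\rho$, that is, a function which is positive and locally Lipschitz away from the origin and satisfies $\rho(t\circ x)=t\rho(x)$ and $\rho(x^{-1})=\rho(x)$. Write $\Sigma=\{\rho=1\}$ and $x'=\rho(x)^{-1}\circ x$. Haar measure is normalized so that $dx=t^{\QQ-1}dt\,d\sigma(\theta)$ for $x=t\circ\theta$, where $\sigma$ is a probability measure on $\Sigma$.

Now take $k\geq1$ such groups and put $\GG=\HH_1\times\cdots\times\HH_k$ and $\bS=\Sigma_1\times\cdots\times\Sigma_k$. Let $\Omega\in L^1(\bS)$ satisfy
\begin{equation}\label{cancel}
\int_{\Sigma_\ell}\Omega(\theta_1,\ldots,\theta_k)\,d\sigma_\ell(\theta_\ell)=0,\qquad 1\leq\ell\leq k.
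\end{equation}
The $k$-parameter rough singular integral is defined for $f\in C_c^\infty(\GG)$ by
\[
T_\Omega f(x)=\lim_{\epsilon_1,\ldots,\epsilon_k\to0}\int_{\{\rho_\ell(z_\ell)>\epsilon_\ell\ \forall\ell\}}f(xz^{-1})K(z)\,dz,
\qquad K(z)=\frac{\Omega(z_1',\ldots,z_k')}{\prod_\ell\rho_\ell(z_\ell)^{\QQ_\ell}}.
\]

For one parameter, the $L^p$ theory begins with Calder\'on and Zygmund \cite{CZ}. The endpoint $p=1$ took much longer. After the work of Christ \cite{Ch1}, Christ--Rubio de Francia \cite{CR} and Hofmann \cite{Hof}, Seeger \cite{Se} proved that $T_\Omega$ is of weak type $(1,1)$ on $\R^n$ when $\Omega\in L\log L$. Tao \cite{Tao} extended this to all homogeneous groups, and Lai \cite{Lai} recently treated the maximal truncations on $\R^n$.

Homogeneous singular integrals on product spaces were introduced by R. Fefferman \cite{RF1}. For $k=2$ and $1<p<\infty$, Duoandikoetxea \cite{Du} proved $L^p$ boundedness when $\Omega\in L^q$, $q>1$. The optimal condition $\Omega\in L(\log L)^2$ is due to Al-Salman--Al-Qassem--Pan \cite{AAP} on Euclidean spaces and to Ding--Sato \cite{DS} on homogeneous groups. Fan and Li \cite{FL} obtained quantitative weighted bounds.

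With $k$ parameters, the natural replacement for weak type $(1,1)$ is the weak $L(\log L)^{k-1}$ inequality, which Jessen, Marcinkiewicz and Zygmund \cite{JMZ} found for the strong maximal function. For bi-parameter singular integrals with regular kernels, such estimates were proved by C. Fefferman \cite{CF} and R. Fefferman \cite{RF2}, and on products of stratified groups by Cowling--Lee--Li--Pipher \cite{CLLP}. To our knowledge, the endpoint for rough kernels has remained open, even for $\Omega\in L^\infty(\mathbb S^1\times\mathbb S^1)$. The product methods use the smoothness of the kernel. The theorems of Seeger and Tao cannot simply be iterated, because a rough $\Omega$ need not be an absolutely convergent sum of tensor products.

We settle this problem for every $k$, under the optimal size condition on $\Omega$. For integers $r\geq0$ let
\[
\Phi_r(t)=\min\{t,t^2\}\log^r(e+t),
\]
and let $\|\cdot\|_{L(\log L)^k}$ be the Luxemburg norm associated with $t\log^k(e+t)$.

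\begin{theorem}\label{main}
Let $k\geq1$, and let $\Omega\in L(\log L)^k(\bS)$ satisfy \eqref{cancel}. Then for all $f\in C_c^\infty(\GG)$ and $\lambda>0$,
\begin{equation}\label{endpoint}
|\{x\in\GG:|T_\Omega f(x)|>\lambda\}|\leq C\int_\GG\Phi_{k-1}\Big(\frac{\|\Omega\|_{L(\log L)^k}|f(x)|}{\lambda}\Big)dx,
\end{equation}
where $C$ depends only on the groups and their norms.
\end{theorem}

Thus $T_\Omega$ extends, with convergence in measure, to $L(\log L)^{k-1}(\GG)$. Integrating \eqref{endpoint} in $\lambda$ gives $\|T_\Omega\|_{L^p\to L^p}\leq C(p-1)^{-k}\|\Omega\|_{L(\log L)^k}$ for $1<p\leq 3/2$. The power $k-1$ in \eqref{endpoint} is optimal for every nonzero $\Omega$, and the power $k$ is optimal already on products of planes; see Section \ref{sharp}.

The proof has three steps.

\smallskip
$\bullet$ We factor the operator without decomposing $\Omega$ into tensor products. Let $\cT$ be the one-parameter operator that sends a function $G(y,\theta)$, of mean zero in $\theta$, to
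\[
\cT G(x)={\rm p.v.}\int_\HH\frac{G(y,(y^{-1}x)')}{\rho(y^{-1}x)^{\QQ}}\,dy.
\]
Then $T_\Omega f=\cT^1\cdots\cT^k(f\otimes\Omega)$. On the part of $\Omega$ of size $2^m$, we split each factor into a main part $\cL$, whose frequencies are within a factor $2^{Cm}$ of the natural one, and a remainder $\cH$.

\smallskip
$\bullet$ We prove a vector-valued weak type $(1,1)$ estimate for $\cH$, in a form that can be iterated. It rests on Tao's key proposition in \cite{Tao}, which allows a different kernel on each Calder\'on--Zygmund cube.

\smallskip
$\bullet$ The term $\cL^1\cdots\cL^k$ is an average of tensor products, and weak type estimates cannot be averaged. We construct one exceptional set, outside which all these tensor products obey an essentially convex estimate. This is a theorem on product martingales, with constants independent of the spacing of the filtrations (Proposition \ref{stop}). It is this uniformity that gives the optimal condition on $\Omega$.

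\smallskip
Mixed-norm $L^p$ estimates for operators related to the adjoint of $\cT$ are classical in the method of rotations; see \cite{CDR}. Iterating vector-valued weak type estimates is also a known route to multi-parameter endpoints; see \cite{BP} for a recent example.

As an application, consider the rough strong maximal operator
\[
M_\Omega f(x)=\sup_{r_1,\ldots,r_k>0}\frac1{\prod_\ell r_\ell^{\QQ_\ell}}\int_{\{\rho_\ell(z_\ell)<r_\ell\ \forall\ell\}}|\Omega(z_1',\ldots,z_k')|\,|f(xz^{-1})|\,dz.
\]
The next result contains both the strong maximal theorem \cite{JMZ} and the maximal theorem of Christ and Rubio de Francia \cite{CR}.

\begin{theorem}\label{main2}
Let $\Omega\in L(\log L)^k(\bS)$, with no cancellation assumed. Then \eqref{endpoint} holds for all measurable $f$, with $M_\Omega$ in place of $T_\Omega$.
\end{theorem}

Finally, we turn to weights. For $k=2$, Fan and Li \cite[Theorem 1.3]{FL} bounded the norm of $T_\Omega$ on $L^2(w)$ by a multiple of $[w]_{A_2}^{12}[w]_{A_\infty}^2$, and left open whether this could be lowered. Our factorization gives the following, under the same type of hypothesis. The notation is recalled in Section \ref{weights}.

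\begin{theorem}\label{main3}
Let $k=2$. There are constants $c,C$, depending only on the groups and their norms, with the following property. If $w$ is a product $A_2$ weight and $\Omega\in L^q(\bS)$ satisfies \eqref{cancel}, where $c\,(w)_{A_2}\leq q\leq\infty$, then
\[
\|T_\Omega\|_{L^2(w)\to L^2(w)}\leq C\|\Omega\|_q[w]_{A_2}^2(w)_{A_2}^2\leq C\|\Omega\|_q[w]_{A_2}^4.
\]
\end{theorem}

This is the square of the one-parameter bound in \cite{HRT,FL}, and we do not claim that it is sharp. We also leave open the analogue of Theorem \ref{main} for multi-parameter maximal truncations.

Section \ref{prelim} collects the preliminaries. Theorems \ref{main}, \ref{main2} and \ref{main3} are proved in Sections \ref{proofmain}, \ref{maximal} and \ref{weights}, respectively.

\section{Preliminaries}\label{prelim}

\subsection{Dyadic cubes}
Equip $\HH$ with the quasi-distance $d(x,y)=\rho(x^{-1}y)$. Let $B(x,r)$ denote its balls and $\cM$ the Hardy--Littlewood maximal operator. By \cite[Theorem 11]{Ch2}, after repeating generations, there are partitions $\D_j$, $j\in\Z$, of $\HH$ up to a null set, such that $\D_j$ refines $\D_{j+1}$ and every $Q\in\D_j$ satisfies
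\begin{gather}
B(x_Q,c2^j)\subset Q\subset B(x_Q,C2^j),\notag\\
|\{x\in Q:d(x,\HH\setminus Q)\leq t2^j\}|\leq Ct^\eta|Q|\qquad(t>0),\label{boundary}
\end{gather}
for some fixed $\eta\in(0,1]$. A cube $Q\in\D_j$ always carries its generation $j(Q)=j$. We write $\av f_Q$ for the average of $f$ on $Q$, $\EE_j$ for the conditional expectation with respect to $\D_j$, and $Mf=\sup_j\EE_j|f|$.

Let $X$ be a Banach space and $G\in L^2(\HH;X)$. The maximal cubes $Q$ with $\av{\|G\|}_Q>1$ give the Calder\'on--Zygmund decomposition $G=g+\sum_Qb_Q$. Here $b_Q$ is supported in $Q$ and has mean zero, and
\begin{equation}\label{CZ}
\int\|b_Q\|\lesssim|Q|,\qquad \sum_Q|Q|+\int\|g\|^2\lesssim\int\Phi_0(\|G\|).
\end{equation}
Note that $\EE_jb_Q$ is supported in $Q$ for all $j$, and vanishes for $j\geq j(Q)$.

\subsection{Modular inequalities}
It is convenient to define, in addition, $\Phi_{-1}(t)=\min\{t,1\}^2$. For $-1\leq r\leq k$ and $a,t\geq0$,
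\begin{equation}\label{growth}
\Phi_r(at)\lesssim(1+a^2)\Phi_r(t),\qquad\Phi_r(t)\lesssim t^2.
\end{equation}
For $r\geq0$ the function $\Phi_r(t)/t$ is nondecreasing. Hence $\Phi_r$ is superadditive, and it is comparable to the convex function $\int_0^t\Phi_r(u)\,du/u$. In particular, Jensen's inequality holds for $\Phi_r$ up to a constant, for any measure of bounded total mass. Finally,
\begin{equation}\label{layers}
\Phi_0(t)\approx\int_1^\infty\min\{t,\lambda\}^2\frac{d\lambda}{\lambda^2}.
\end{equation}

\begin{definition}
An operator $V:L^2(\HH;X)\to L^2(\HH;Y)$ is \emph{admissible} if $G\mapsto\|VG(\cdot)\|_Y$ is sublinear and $V$ is of strong type $(2,2)$ and of weak type $(1,1)$, with constants $\lesssim1$.
\end{definition}

\begin{lemma}\label{modular}
If $V$ is admissible and $-1\leq r<k$, then $\int\Phi_r(\|VG\|)\lesssim\int\Phi_{r+1}(\|G\|)$.
\end{lemma}

\begin{proof}
By \eqref{growth}, we may treat separately the parts of $G$ where $\|G\|\leq1$ and where $\|G\|>1$. The first is handled by the $L^2$ bound. For the second, splitting at height $\lambda$ gives $|\{\|VG\|>\lambda\}|\lesssim\int\Phi_0(\|G\|/\lambda)$. Integrate this against $d\Phi_r(\lambda)$, and use
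\[
\int_0^\infty\Phi_0(t/\lambda)\,d\Phi_r(\lambda)\lesssim t\log^{r+1}(e+t),\qquad t\geq1.\qedhere
\]
\end{proof}

The next lemma is a modular version of a familiar fact; compare \cite{FJ}.

\begin{lemma}\label{median}
Let $(J_\iota)$ be a countable family of cubes, with repetitions allowed. Let $A_\iota\subset J_\iota$ satisfy $|A_\iota|\geq|J_\iota|/2$, and let $a_\iota\geq0$. Put $W=(\sum a_\iota^2\chi_{J_\iota})^{1/2}$ and $V=(\sum a_\iota^2\chi_{A_\iota})^{1/2}$. Then $\int\Phi_0(W)\lesssim\int\Phi_0(V)$.
\end{lemma}

\begin{proof}
Let $O=\{V>\lambda\}$ and $O^*=\{M\chi_O>1/4\}$, so that $|O^*|\leq4|O|$. If $J_\iota\not\subset O^*$, then $|A_\iota\setminus O|\geq|J_\iota|/4$. Hence
\[
\int\min\{W,\lambda\}^2\leq\lambda^2|O^*|+4\int_{O^c}V^2\leq4\int\min\{V,\lambda\}^2.
\]
Now apply \eqref{layers}.
\end{proof}

\subsection{An estimate of Tao}
Fix a smooth $\varphi\geq0$ supported in $[1/2,2]$ with $\sum_j2^{-j}t\varphi(2^{-j}t)=1/\ln2$. Then $\beta(r)=\int_{r/2}^r\varphi$ is supported in $[1/2,4]$, and $\sum_j\beta(2^{-j}r)=1$. For a function $\Theta$ on $\Sigma$ put
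\[
K_j[\Theta](x)=\beta(2^{-j}\rho(x))\,\Theta(x')\,\rho(x)^{-\QQ}.
\]

\begin{lemma}[{\cite[Proposition 8.1]{Tao}}]\label{tao}
Given $C_0\geq1$, there are $s_0,\epsilon>0$ with the following property. Let $s\geq s_0$ be an integer. Let $\mathcal J$ be a finite family of disjoint balls $J$, of dyadic radii $2^{j(J)}$, with $\sum|J|\lesssim1$. Let $a_J$ be smooth functions supported in $C_0J$, with $\int a_J=0$ and $\|a_J\|_1\lesssim|J|$. Then there is a set $E_s$ with $|E_s|\lesssim2^{-\epsilon s}$ such that, for all $\Theta_J\in L^2(\Sigma)$,
\[
\Big\|\sum_{J\in\mathcal J}a_J*K_{j(J)+s}[\Theta_J]\Big\|_{L^{4/3}(\HH\setminus E_s)}\lesssim2^{-\epsilon s}\Big(\sum_{J\in\mathcal J}|J|\,\|\Theta_J\|_2^2\Big)^{1/2}.
\]
\end{lemma}

Tao's statement is more general. It allows any exponent in $(1,2)$, and kernels
\[
2^{-j}\int_0^\infty\varphi(2^{-j}t)\,t^{-\QQ}F_J(t^{-1}\circ x)\,dt
\]
with arbitrary $L^2$ functions $F_J$ on the unit annulus. We have taken $F_J(x)=\Theta_J(x')\rho(x)^{-\QQ}\chi_{\{1\leq\rho(x)\leq2\}}$. By splitting and rescaling $F_J$, any fixed annulus may be used, so the choice of homogeneous norm is immaterial.

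\subsection{Notation}
We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on the groups and their norms, and $A\approx B$ if $A\lesssim B\lesssim A$. The letter $\gamma$ denotes a small positive constant of the same kind, which may be decreased finitely many times. Inclusions between measurable sets are understood up to null sets. We put
\[
f*\mu(x)=\int f(xz^{-1})\,d\mu(z),\qquad\tau_hf(x)=f(xh),\qquad[k]=\{1,\ldots,k\}.
\]
On $\GG$, a superscript $\ell$ on a one-parameter operator means that it acts in the $\ell$-th variable. The dyadic strong maximal operator $M_{\rm s}$ is taken over all products of cubes. Since $M_{\rm s}\leq M^1\cdots M^k$, it is bounded on $L^2$.

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{Factorization and frequency decomposition}
On a single group $\HH$, define measures $\mu_j^\theta$, $\bar\mu_j$ and $\kappa_j^\theta$, for $\theta\in\Sigma$, by
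\[
\int u\,d\mu_j^\theta=\int_0^\infty u(t\circ\theta)\beta(2^{-j}t)\frac{dt}t,\qquad
\bar\mu_j=\int_\Sigma\mu_j^\theta\,d\sigma(\theta),\qquad\kappa_j^\theta=\mu_j^\theta-\bar\mu_j.
\]
Then $\int\Theta(\theta)\mu_j^\theta\,d\sigma(\theta)=K_j[\Theta]$. The measure $\kappa_j^\theta$ has integral zero, has total variation $\lesssim1$, and is supported in $\{\rho\leq2^{j+2}\}$.

Let $(\eps_j)$ be a finitely supported real sequence with $|\eps_j|\leq1$. No constant below depends on it. For a function $G$ on $\HH\times\Sigma$ put
\[
\cT_jG=\int_\Sigma G(\cdot,\theta)*\kappa_j^\theta\,d\sigma(\theta),\qquad\cT=\sum_j\eps_j\cT_j.
\]
On $\GG$, choose one sequence $(\eps_j^\ell)$ for each factor. The operator $\cT^\ell$ acts in $(x_\ell,\theta_\ell)$ and integrates out $\theta_\ell$. For any $\Omega\in L^1(\bS)$ define
\begin{equation}\label{factor}
T_\Omega^\eps f=\cT^1\cdots\cT^k(f\otimes\Omega).
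\end{equation}

\begin{proposition}\label{key}
If $\|\Omega\|_{L(\log L)^k}\leq1$ and $f\in L^2(\GG)$, then
\[
|\{|T_\Omega^\eps f|>1\}|\lesssim\int_\GG\Phi_{k-1}(|f|).
\]
\end{proposition}

This implies Theorem \ref{main}. Indeed, under \eqref{cancel} all terms containing some $\bar\mu_j$ vanish, so $T_\Omega^\eps$ is convolution with $K(z)\prod_\ell\sum_j\eps_j^\ell\beta(2^{-j}\rho_\ell(z_\ell))$. Take $\eps_j^\ell=1$ for $|j|\leq L$ and $\eps_j^\ell=0$ otherwise. For $f\in C_c^\infty$ these smooth truncations converge pointwise to $T_\Omega f$ as $L\to\infty$. Fatou's lemma and homogeneity give \eqref{endpoint}.

For an integer $N\geq1$, let $D_j^N=\EE_{j-N}-\EE_{j+N}$, acting in the group variable. We split
\[
\cT=\cL_N+\cH_N,\qquad\cL_N=\sum_j\eps_j\cT_jD_j^N,\qquad\cH_N=\sum_j\eps_j\cT_j(I-D_j^N).
\]
In Sections \ref{L2sec}--\ref{lowsec} we work on a single group.

\subsection{$L^2$ estimate for $\cH_N$}\label{L2sec}
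Here $\|G\|_2$ is the norm in $L^2(\HH\times\Sigma)$.

\begin{lemma}\label{transl}
For $h\in\HH$, $\theta,\vartheta\in\Sigma$, and integers $i\leq j$ and $s\geq0$,
\begin{align}
\|(\tau_h-I)\EE_jf\|_2&\lesssim(2^{-j}\rho(h))^\gamma\|f\|_2,\label{t1}\\
|\langle(\EE_{j-s}f)*\kappa_j^\theta,\,g*\kappa_i^\vartheta\rangle|&\lesssim2^{s-\gamma(j-i)}\|f\|_2\|g\|_2,\label{t2}\\
\|(\tau_h-I)\cT_jG\|_2&\lesssim(2^{-j}\rho(h))^\gamma\|G\|_2.\label{t3}
\end{align}
\end{lemma}

\begin{proof}
If $x$ and $xh$ lie in different cubes of $\D_j$, then both lie in boundary layers of width $\rho(h)$. Since $\EE_jf$ is constant on cubes, \eqref{boundary} gives \eqref{t1} with exponent $\eta/2$.

For \eqref{t2}, put $v=\EE_{j-s}f$ and $u=v*\kappa_j^\theta$. The inner product equals $\int\langle\tau_hu-u,g\rangle\,d\kappa_i^\vartheta(h)$. Since $xhz^{-1}=xz^{-1}(zhz^{-1})$,
\[
\|\tau_hu-u\|_2\lesssim\sup_{\rho(z)\leq2^{j+2}}\|(\tau_{zhz^{-1}}-I)v\|_2.
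\]
On bounded sets we have $|zhz^{-1}|\lesssim|h|\lesssim\rho(h)^{\alpha_1}$ and $\rho(x)\lesssim|x|^{1/\alpha_n}$, where $|\cdot|$ is the Euclidean norm. By dilation, $\rho(zhz^{-1})\lesssim2^j2^{-(j-i)\alpha_1/\alpha_n}$ when $\rho(h)\leq 2^{i+2}$. Now apply \eqref{t1}.

For \eqref{t3}, we may assume that $j=0$ and $\rho(h)\leq1$. Let $\mathcal AG=\int G(\cdot,\theta)*\mu_0^\theta\,d\sigma(\theta)$. Since $\cT_0G=\mathcal A(G-\int G\,d\sigma)$, it suffices to treat $\mathcal A$. We have $\mathcal A\mathcal A^*g=g*\zeta$, where
\begin{align*}
\int u\,d\zeta&=\iiint u\big((t\circ\theta)^{-1}(rt\circ\theta)\big)\beta(t)\beta(rt)\,\frac{dt}t\frac{dr}r\,d\sigma(\theta)\\
&=\int_{1/8}^8\int_\HH u(\Gamma_r(x))\,a_r(x)\,dx\,\frac{dr}r,
\end{align*}
with $\Gamma_r(x)=x^{-1}(r\circ x)$ and $a_r=\beta(\rho)\beta(r\rho)\rho^{-\QQ}$. The functions $a_r$ are uniformly Lipschitz and are supported in a fixed compact set.

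The group law is triangular, so the $i$-th coordinate of $\Gamma_r(x)$ is $(r^{\alpha_i}-1)x_i$ plus a polynomial in $x_1,\ldots,x_{i-1}$. Let $0<\delta\leq1$. For $|r-1|\geq\delta$, the map $\Gamma_r$ is therefore a bijection with constant Jacobian of modulus $\gtrsim\delta^n$, and its inverse is a polynomial of bounded degree with coefficients $O(\delta^{-C})$. These values of $r$ contribute to $\zeta$ a function with Lipschitz constant $O(\delta^{-C})$, supported in a fixed compact set. The other values contribute an integrable function of mass $O(\delta)$. Hence
\[
\|(\tau_h-I)\mathcal A\|^2\leq2\|(\tau_h-I)\mathcal A\mathcal A^*\|\leq2\|\tau_h\zeta-\zeta\|_1\lesssim\delta+\delta^{-C}\rho(h)^{\alpha_1}.
\]
Taking $\delta$ to be a small power of $\rho(h)$ proves \eqref{t3}.
\end{proof}

Fix a smooth $\phi\geq0$ with integral one, supported in $B(0,1)$, and let $\phi_t(x)=t^{-\QQ}\phi(t^{-1}\circ x)$. For $0<t\leq1$, the function $\psi=\kappa_j^\theta*\phi_{t2^j}$ has integral zero and is supported in $B(0,C2^j)$. Rescaling to $j=0$ and differentiating, we get
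\begin{equation}\label{holder}
|\psi(hx)-\psi(x)|+|\psi(xh)-\psi(x)|\lesssim t^{-C}2^{-j\QQ}(2^{-j}\rho(h))^{\alpha_1},\qquad\rho(h)\lesssim2^j.
\end{equation}

\begin{proposition}\label{L2}
We have $\|\cH_NG\|_2\lesssim2^{-\gamma N}\|G\|_2$.
\end{proposition}

\begin{proof}
Put $G_i=(\EE_{i-1}-\EE_i)G$, so that $\sum_i\|G_i\|_2^2=\|G\|_2^2$ and
\[
\cH_NG=\sum_{s\geq N\ \text{or}\ s<-N}\ \sum_j\eps_ju_{j,s},\qquad u_{j,s}=\cT_jG_{j-s}.
\]
We claim that
\begin{equation}\label{single}
\|u_{j,s}\|_2\lesssim2^{-\gamma|s|}\|G_{j-s}\|_2.
\end{equation}
For $s\leq0$ this follows from \eqref{t1}, because $\kappa_j^\theta$ has integral zero. Let $s>0$ and $0<t\leq1$. By \eqref{t3},
\[
\|u_{j,s}-u_{j,s}*\phi_{t2^j}\|_2\lesssim t^\gamma\|G_{j-s}\|_2.
\]
Since $G_{j-s}(\cdot,\theta)$ has mean zero on every cube of $\D_{j-s}$, \eqref{holder} and Young's inequality give
\[
\|u_{j,s}*\phi_{t2^j}\|_2\lesssim t^{-C}2^{-\alpha_1s}\|G_{j-s}\|_2.
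\]
Taking $t$ to be a small power of $2^{-s}$ proves \eqref{single}.

By \eqref{single} and \eqref{t2},
\[
|\langle u_{j,s},u_{i,s}\rangle|\lesssim\min\{2^{-2\gamma|s|},2^{|s|-\gamma|j-i|}\}\|G_{j-s}\|_2\|G_{i-s}\|_2.
\]
Schur's test yields $\|\sum_j\eps_ju_{j,s}\|_2\lesssim(1+|s|)^{1/2}2^{-\gamma|s|}\|G\|_2$. It remains to sum in $s$ and decrease $\gamma$.
\end{proof}

\subsection{Calder\'on--Zygmund theory of $\cH_N$}
We first put Lemma \ref{tao} in the form that we need.

\begin{lemma}\label{tao2}
Let $X$ be a separable Hilbert space and $\mathcal Q$ a family of disjoint cubes with $\sum|Q|<\infty$. Suppose that $b_Q:\HH\to L^2(\Sigma;X)$ is supported in $Q$, has mean zero, and satisfies $\int\|b_Q\|\leq|Q|$. Then, for all $s$ larger than a constant $s_1$,
\[
\Big\|\sum_{Q\in\mathcal Q}\cT_{j(Q)+s}b_Q\Big\|_{L^{4/3}(\HH;X)}\lesssim2^{-\gamma s}\Big(\sum_{Q\in\mathcal Q}|Q|\Big)^{3/4}.
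\]
\end{lemma}

\begin{proof}
We may assume that $\mathcal Q$ is finite. We use only that the cubes are disjoint and comparable to balls, so after a dyadic dilation we may also assume that $\sum|Q|\approx1$.

First let $b_Q=a_Q\otimes\Theta_Q$, where $a_Q$ is a scalar function supported in $Q$, with $\int a_Q=0$ and $\|a_Q\|_1\leq|Q|$. For the moment we put no restriction on $\|\Theta_Q\|_2$. Write
\[
u_Q=\cT_{j(Q)+s}b_Q=a_Q*K_{j(Q)+s}\Big[\Theta_Q-\int\Theta_Q\,d\sigma\Big],\qquad A=\Big(\sum_Q|Q|\,\|\Theta_Q\|_2^2\Big)^{1/2}.
\]
We claim that
\begin{equation}\label{tensor}
\Big\|\sum_Qu_Q\Big\|_{4/3}\lesssim2^{-\gamma s}A.
\end{equation}
Suppose that $X=\mathbb C$. The function $u_Q$ is supported in a ball $B_Q\supset Q$ of radius $C2^{j(Q)+s}$, and $\|u_Q\|_2\lesssim|Q||B_Q|^{-1/2}\|\Theta_Q\|_2$. Thus, for $g\in L^3$,
\[
\sum_Q\int|u_Qg|\lesssim\sum_Q|Q|\,\|\Theta_Q\|_2\av{|g|^2}_{B_Q}^{1/2}\lesssim A\Big(\int_{\bigcup Q}\cM(|g|^2)\Big)^{1/2}\lesssim A\|g\|_3.
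\]
So $\|\sum u_Q\|_{3/2}\lesssim A$. By mollification we may take $a_Q$ smooth and supported in a ball comparable to $Q$. Apply Lemma \ref{tao} to balls inscribed in the cubes. It controls the sum off $E_s$, while on $E_s$ H\"older's inequality gives the bound $C|E_s|^{1/12}A$. This proves \eqref{tensor} for $X=\mathbb C$. For general $X$, expand $\Theta_Q$ in an orthonormal basis of $X$, apply the scalar estimate to the sum of the coordinates with random signs, and use Khintchine's inequality.

Now let $b_Q=\sum_i\chi_{F_i}\otimes\Theta_i$ be a simple function of mean zero, with disjoint sets $F_i\subset Q$. Then
\[
b_Q=\sum_i\Big(\chi_{F_i}-\frac{|F_i|}{|Q|}\chi_Q\Big)\otimes\Theta_i,\qquad\sum_i|F_i|\,\|\Theta_i\|_2\leq|Q|.
\]
Hence $b_Q/2$ is a convex combination of tensors $a_Q\otimes\Theta_Q$ as above, with $\|\Theta_Q\|_2\leq1$. The norm to be estimated is convex in each $b_Q$, so the lemma follows from \eqref{tensor} and density.
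\end{proof}

We now fix $\gamma$ so that all the preceding estimates hold. Fix also an integer $\Lambda>\max\{s_1,2/\gamma\}$, and set
\[
N_m=\Lambda m,\qquad m\geq1.
\]
Let $\Pi$ be a product of some of the spheres $\Sigma_\ell$, with its probability measure; the empty product is a point. For $F\in L^2(\Pi)$ put $\|F\|_{(m)}=\|F\|_1+2^{-m}\|F\|_2$. Let $Y_r(\Pi)$ be the space of sequences $(F_m)_{m\geq1}$ with
\[
\|(F_m)\|_{Y_r}=\sum_{m\geq1}m^r\|F_m\|_{(m)}<\infty.
\]
We shall use that
\begin{equation}\label{norms}
2^{-m}\|F\|_2\leq\|F\|_{(m)}\leq2\|F\|_2,\qquad\int_\Sigma\|F(\theta,\cdot)\|_{(m)}\,d\sigma(\theta)\leq\|F\|_{(m)},
\end{equation}
where, in the second inequality, $F$ is a function on $\Sigma\times\Pi$.

\begin{proposition}\label{high}
For $0\leq r<k$, the operator $\mathbf H:(G_m)\mapsto(\cH_{N_m}G_m)$ is admissible from $Y_{r+1}(\Sigma\times\Pi)$-valued functions to $Y_r(\Pi)$-valued functions.
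\end{proposition}

\begin{proof}
By Proposition \ref{L2}, Fubini's theorem and \eqref{norms},
\[
\|\mathbf HG\|_{L^2(Y_r)}\lesssim\sum_mm^r2^{-2m}\|G_m\|_{L^2(\HH\times\Sigma\times\Pi)}\leq\sum_m2^{-m}\|G\|_{L^2(Y_{r+1})}.
\]
This is the $L^2$ bound.

For the weak type bound it suffices to consider height one. Apply \eqref{CZ} in the space $Y_{r+1}$. The good part is handled by the $L^2$ bound. Write $b_Q=(b_{Q,m})_m$. The function $(I-D_j^{N_m})b_{Q,m}$ is supported in $Q$ for every $j$, and equals $b_{Q,m}$ if $j\geq j(Q)+N_m$. Thus, outside $\bigcup_QB(x_Q,C2^{j(Q)})$, we have $\cH_{N_m}\sum_Qb_{Q,m}=U_m+V_m$, where
\begin{align*}
U_m&=\sum_Q\sum_{j(Q)<j<j(Q)+N_m}\eps_j\cT_j(I-D_j^{N_m})b_{Q,m},\\
V_m&=\sum_{s\geq N_m}\sum_Q\eps_{j(Q)+s}\cT_{j(Q)+s}b_{Q,m}.
\end{align*}
By Minkowski's inequality and \eqref{norms}, $\int\|\cT_jF\|_{(m)}\lesssim\int\|F\|_{(m)}$. Therefore
\[
\|(U_m)\|_{L^1(Y_r)}\lesssim\sum_Q\sum_mm^rN_m\int\|b_{Q,m}\|_{(m)}\lesssim\sum_Q|Q|.
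\]
Moreover, $\int\|b_{Q,m}\|_{L^2(\Sigma\times\Pi)}\lesssim2^mm^{-r-1}|Q|$. Lemma \ref{tao2}, with $X=L^2(\Pi)$, gives
\[
\|(V_m)\|_{L^{4/3}(Y_r)}\lesssim\sum_m2^m2^{-\gamma N_m}\Big(\sum_Q|Q|\Big)^{3/4}\lesssim\Big(\sum_Q|Q|\Big)^{3/4}.
\]
Chebyshev's inequality and \eqref{CZ} finish the proof.
\end{proof}

\subsection{Martingale estimates for $\cL_N$}\label{lowsec}
Sorting the scales into residue classes, we write
\begin{equation}\label{residue}
\cL_NG=\sum_{\nu=1}^{2N}\int_\Sigma L_{N,\nu,\theta}\big(G(\cdot,\theta)\big)\,d\sigma(\theta),\qquad
L_{N,\nu,\theta}f=\sum_{j\in\nu+2N\Z}\eps_j(D_j^Nf)*\kappa_j^\theta.
\end{equation}
Within one class, the functions $D_j^Nf$ are martingale differences.

\begin{lemma}\label{low}
The following hold uniformly in $N$, $\nu$ and $\theta$.

{\rm(a)} The operator $L_{N,\nu,\theta}$ is admissible on scalar functions.

{\rm(b)} Let $d_j$, $j\in\nu+2N\Z$, be $L^2$ functions with values in a separable Hilbert space, only finitely many of them nonzero. If each $d_j$ is constant on the cubes of $\D_{j-N}$, then
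\[
\int\Phi_0\Big(\Big|\sum_jd_j*\kappa_j^\theta\Big|\Big)\lesssim\int\Phi_0\Big(\Big(\sum_j|d_j|^2\Big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
Let $d_j$ be as in (b). If $j-i=2Nl\geq0$, then \eqref{t2}, summed over coordinates, and the trivial bound give
\[
|\langle d_j*\kappa_j^\theta,d_i*\kappa_i^\theta\rangle|\lesssim\min\{1,2^{N(1-2\gamma l)}\}\|d_j\|_2\|d_i\|_2.
\]
The coefficient is summable in $l$, uniformly in $N$. Hence
\begin{equation}\label{lowL2}
\Big\|\sum_jd_j*\kappa_j^\theta\Big\|_2^2\lesssim\sum_j\|d_j\|_2^2.
\end{equation}

In particular, $L_{N,\nu,\theta}$ is bounded on $L^2$. Apply it to a function $b_Q$ from \eqref{CZ}. The terms with $j\leq j(Q)$ are supported in $B(x_Q,C2^{j(Q)})$, and those with $j\geq j(Q)+N$ vanish. At most one term remains, and its $L^1$ norm is $\lesssim\|b_Q\|_1$. This proves (a).

For (b) we use Davis's decomposition \cite{Da}. Let
\[
S_j=\Big(\sum_{i\geq j}|d_i|^2\Big)^{1/2},\qquad S=\sup_jS_j,\qquad d_j'=d_j\chi_{\{S_j\leq2S_{j+2N}\}},\qquad d_j''=d_j-d_j'.
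\]
For $\lambda>0$ put $d_j^\lambda=d_j'\chi_{\{S_{j+2N}\leq\lambda\}}$. All these pieces of $d_j$ are constant on the cubes of $\D_{j-N}$. At a given point, considering the least $j$ with $d_j^\lambda\neq0$ shows that $\sum_j|d_j^\lambda|^2\leq4\min\{S,\lambda\}^2$.

The function $S_{j+2N}$ is constant on the cubes of $\D_{j+N}$. So $d_j'-d_j^\lambda$ is supported in a union of such cubes, each contained in $\{S>\lambda\}$. Its convolution with $\kappa_j^\theta$ is then supported in $\{\cM\chi_{\{S>\lambda\}}>c\}$, for a small constant $c$. By \eqref{lowL2},
\[
\int\min\Big\{\Big|\sum_jd_j'*\kappa_j^\theta\Big|,\lambda\Big\}^2\lesssim\lambda^2|\{S>\lambda\}|+\sum_j\|d_j^\lambda\|_2^2\lesssim\int\min\{S,\lambda\}^2.
\]
By \eqref{layers}, this gives the required bound for $d'$.

At each point, $S_j$ at least doubles from one index with $d_j''\neq0$ to the next smaller one. Hence
\[
\sum_j|d_j''|\chi_{\{S_j\leq1\}}\leq2\min\{S,1\},\qquad\sum_j|d_j''|\chi_{\{S_j>1\}}\leq2S\chi_{\{S>1\}}.
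\]
For the first part of $d''$ use \eqref{lowL2} and $\Phi_0(t)\leq t^2$. For the second use the triangle inequality in $L^1$ and $\Phi_0(t)\leq t$. Both contributions are $\lesssim\int\Phi_0(S)$.
\end{proof}

\subsection{A stopped square function on the product group}
A \emph{grid} is a $k$-tuple $(Z_1,\ldots,Z_k)$ of two-sided infinite arithmetic progressions in $\Z$. Its rectangles are the products $R=I_1\times\cdots\times I_k$ of cubes with $j(I_\ell)\in Z_\ell$. Let $\widehat I_\ell$ be the ancestor of $I_\ell$ whose generation is the next element of $Z_\ell$. For $B\subset[k]$ put
\[
R^B=\prod_{\ell\in B}I_\ell\times\prod_{\ell\notin B}\widehat I_\ell,\qquad\widehat R=R^{\varnothing},\qquad
c_R(f)=\sum_{B\subset[k]}(-1)^{k-|B|}\av f_{R^B}.
\]
Thus $c_R(f)$ is the value on $R$ of the product martingale difference of $f$. For a set $E\subset\GG$, the stopped square function is
\[
\cS^Ef=\Big(\sum_{R:\ \widehat R\not\subset E}|c_R(f)|^2\chi_R\Big)^{1/2}.
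\]
The ratios $|\widehat I_\ell|/|I_\ell|$ may be arbitrarily large. All constants in this subsection are independent of the grid.

\begin{proposition}\label{stop}
Let $\Xi$ be a countable probability space, with expectation $\Ex$. For each $\omega\in\Xi$, let a grid be given, and let $\cS_\omega^E$ be its stopped square function. Let $f_\omega$ be functions on $\GG$ with values in a separable Hilbert space $X$, and suppose that $F=(\Ex|f_\omega|^2)^{1/2}\in L^2(\GG)$. Then there is a set $E\subset\GG$, independent of $\omega$, such that
\[
|E|+\Ex\int_\GG\Phi_0(\cS_\omega^Ef_\omega)\lesssim\int_\GG\Phi_{k-1}(F).
\]
\end{proposition}

We shall argue by induction on $k$. The following rectangles require a separate argument.

\begin{definition}
Fix a grid and a measurable set $U\subset\GG$. A rectangle $R$ is a \emph{corner} of $U$ if
\[
R^{\{\ell\}}\subset U\quad\text{for every }\ell\in[k],\qquad\text{and}\qquad|\widehat R\cap U|\leq2^{-k}|\widehat R|.
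\]
We write $\mathcal C(U)$ for the family of corners.
\end{definition}

No corner contains another. The saving of one logarithm in the next lemma is akin to the theorems of Rey \cite{Rey} and Martikainen \cite{Ma} on incomparable dyadic rectangles in Euclidean space. For corners there is a short direct proof, which also covers the averages over $R^B$.

\begin{lemma}\label{corner}
For $0\leq f\in L^2(\GG)$ and $\varnothing\neq B\subset[k]$,
\begin{equation}\label{corner1}
\sum_{R\in\mathcal C(U)}|R|\big(\av f_{R^B}-2^{k-1}\big)_+\lesssim\int_\GG\Phi_{k-1}(f).
\end{equation}
Consequently,
\begin{equation}\label{corner2}
\sum_{R\in\mathcal C(U)}|R|\av f_{R^B}\lesssim|U|+\int_\GG\Phi_{k-1}(f).
\end{equation}
\end{lemma}

\begin{proof}
If $|U|<\infty$, then \eqref{corner1} with $f=2^k\chi_U$ and $B=[k]$ gives $\sum_{R\in\mathcal C(U)}|R|\lesssim|U|$. So \eqref{corner2} follows from \eqref{corner1}.

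For $k=1$ the corners are disjoint, and $(\av f_R-1)_+\leq\av{\Phi_0(f)}_R$. This proves \eqref{corner1} in that case.

Let $k\geq2$. After relabelling the factors, we may assume that $B'=B\setminus\{k\}$ is nonempty. Write points as $(y,z)$ with $z\in\HH_k$, and rectangles as $R=P\times J$. Put
\[
U^z=\{y:(y,z)\in U\},\qquad U_J=\{y:(y,z)\in U\text{ for a.e. }z\in\widehat J\}.
\]
The corners $P\times J$ of $U$ have three properties.

(i) $P$ is a corner of $U_J$ in $k-1$ parameters. This follows from Fubini's theorem.

(ii) $P$ is a corner of $U^z$ for all $z$ in a subset of $\widehat J$ of measure at least $|\widehat J|/2$. Indeed, the inclusions hold for a.e. $z\in\widehat J$, and Chebyshev's inequality gives $|\widehat P\cap U^z|\leq2^{1-k}|\widehat P|$ on at least half of $\widehat J$.

(iii) For fixed $P$, the cubes $J$ are pairwise disjoint, since $\widehat P\times J\subset U$ and $\widehat P\times\widehat J\not\subset U$.

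Let $m_J(y)$ be the supremum of the averages of $f(y,\cdot)$ over $J$ and its ancestors in the grid, and let $e_J=m_J-m_{\widehat J}\geq0$. Then
\begin{equation}\label{telescope}
\sum_Je_J(y)\chi_J(z)\leq M^kf(y,z),\qquad m_{\widehat J}(y)\leq M^kf(y,z)\quad(z\in\widehat J),
\end{equation}
the first by telescoping. Whether or not $k\in B$, we have $\av f_{R^B}\leq\av{m_J}_{P^{B'}}$. Hence
\[
\big(\av f_{R^B}-2^{k-1}\big)_+\leq u_{P,J}+v_{P,J},
\]
where $u_{P,J}=(\av{e_J}_{P^{B'}}-2^{k-2})_+$ and $v_{P,J}=(\av{m_{\widehat J}}_{P^{B'}}-2^{k-2})_+$. In the sums below, $P\times J$ ranges over $\mathcal C(U)$.

By (i), the induction hypothesis, superadditivity and \eqref{telescope},
\[
\sum_{P,J}|P||J|u_{P,J}\lesssim\sum_J|J|\int\Phi_{k-2}(e_J(y))\,dy\leq\int_\GG\Phi_{k-2}(M^kf).
\]
For the other term, define
\[
V_P(z)=\big(\av{M^kf(\cdot,z)}_{P^{B'}}-2^{k-2}\big)_+\quad\text{if }P\in\mathcal C(U^z),
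\]
and $V_P(z)=0$ otherwise. By (ii) and \eqref{telescope}, $V_P\geq v_{P,J}$ on at least half of $\widehat J$. Fix $P$ and $t>0$. The cubes $J$ with $v_{P,J}>t$ are disjoint by (iii), and they lie in $\{M\chi_{\{V_P>t\}}\geq1/2\}$. Their total measure is thus $\lesssim|\{V_P>t\}|$. Integrating in $t$, and then applying the induction hypothesis for each $z$, we obtain
\[
\sum_{P,J}|P||J|v_{P,J}\lesssim\int\sum_P|P|V_P(z)\,dz\lesssim\int_\GG\Phi_{k-2}(M^kf).
\]
Finally, $\int\Phi_{k-2}(M^kf)\lesssim\int\Phi_{k-1}(f)$ by Lemma \ref{modular}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stop}]
Put $A=\int\Phi_{k-1}(F)$. The construction of $E$ will use only averages, countable operations and level sets. It is therefore measurable in any additional parameter on which the functions $f_\omega$ depend.

\smallskip
\emph{The case $k=1$.} Apply \eqref{CZ} to the $L^2(\Xi;X)$-valued function $(f_\omega)$. This gives $f_\omega=g_\omega+\sum_Qb_{Q,\omega}$, and we take $E=\bigcup Q$. By orthogonality, $\Ex\|\cS_\omega^Eg_\omega\|_2^2\lesssim A$.

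If $\widehat I\not\subset E$, then $\av{b_{Q,\omega}}_{\widehat I}=0$. Also, $\av{b_{Q,\omega}}_I=0$ unless $I\subset Q$ and $j(I)<j(Q)<j(\widehat I)$. For fixed $Q$ and $\omega$, such cubes $I$ are disjoint. Hence
\[
\Ex\Big\|\cS_\omega^E\sum_Qb_{Q,\omega}\Big\|_1\leq\sum_Q\Ex\|b_{Q,\omega}\|_1\lesssim\sum_Q|Q|\lesssim A,
\]
which proves this case.

\smallskip
\emph{The exceptional set for $k\geq2$.} For each $\ell$, let $g_\omega^\ell$ be the sequence of martingale differences of $f_\omega$ in the variable $x_\ell$, along the progression $Z_\ell$ of the grid $\omega$. We regard it as a function with values in $\ell^2(\Z;X)$.

The map $(f_\omega)\mapsto(g_\omega^\ell)$ is admissible in $x_\ell$, with $L^2(\Xi)$ norms on both sides. Indeed, it is bounded on $L^2$, and the bad part in \eqref{CZ} contributes nothing outside the cubes $Q$. The same argument applies to $(f_\omega)\mapsto(\sup_j|\EE_j^\ell f_\omega|)$. Put
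\[
F^\ell=(\Ex|g_\omega^\ell|^2)^{1/2},\qquad f_\omega^*=M^1\cdots M^k|f_\omega|,\qquad F^*=(\Ex(f_\omega^*)^2)^{1/2}.
\]
Lemma \ref{modular}, used once and $k$ times respectively, gives
\begin{equation}\label{aux}
\int\Phi_{k-2}(F^\ell)\lesssim A,\qquad\int\min\{F^*,1\}^2\lesssim A.
\end{equation}

Fix $\ell$, and write points as $(y,z)$ with $z=x_\ell$. For each $z$, the induction hypothesis applied to the functions $g_\omega^\ell(\cdot,z)$ produces a set $E_\ell(z)$. Let $E_\ell=\{(y,z):y\in E_\ell(z)\}$. Integrating in $z$, we get
\begin{equation}\label{fibres}
|E_\ell|+\Ex\iint\Phi_0\Big(\cS_\omega^{E_\ell(z)}\big(g_\omega^\ell(\cdot,z)\big)(y)\Big)\,dy\,dz\lesssim A.
\end{equation}
Now define
\[
E_0=\{F^*>1\}\cup\bigcup_{\ell=1}^kE_\ell,\qquad U=\{M_{\rm s}\chi_{E_0}>1/2\},\qquad E=\{M_{\rm s}\chi_U>2^{-k}\}.
\]
Then $E_0\subset U\subset E$ and $|E|\lesssim A$. If $\widehat R\not\subset E$, then $|\widehat R\cap U|\leq2^{-k}|\widehat R|$. So either $R^{\{\ell\}}\not\subset U$ for some $\ell$, or $R$ is a corner of $U$. We estimate these $k+1$ parts of $\cS_\omega^Ef_\omega$ separately.

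\smallskip
\emph{Rectangles with $R^{\{\ell\}}\not\subset U$.} Write $R=P\times J$, with $J$ in the variable $z=x_\ell$. Then $R^{\{\ell\}}=\widehat P\times J$, and at most half of this set lies in $E_\ell$. Hence
\[
A_{P,J}=\{z\in J:\widehat P\not\subset E_\ell(z)\}
\]
has measure at least $|J|/2$. The coordinates of the vector $c_P(g_\omega^\ell(\cdot,z))$ are the $c_{P\times J}(f_\omega)$ with $J\ni z$. Therefore
\[
\sum_{P,J}|c_{P\times J}(f_\omega)|^2\chi_P(y)\chi_{A_{P,J}}(z)\leq\Big(\cS_\omega^{E_\ell(z)}\big(g_\omega^\ell(\cdot,z)\big)(y)\Big)^2.
\]
Apply Lemma \ref{median} in $z$, for fixed $y$ and $\omega$, and then \eqref{fibres}. This part contributes $\lesssim A$.

\smallskip
\emph{Corners.} Since $\Phi_0(t)\leq t$, the contribution of the corners of the grid $\omega$ is at most
\[
\sum_{R\in\mathcal C(U)}|R|\,|c_R(f_\omega)|\leq\sum_{B\subset[k]}\sum_{R\in\mathcal C(U)}|R|\av{|f_\omega|}_{R^B}.
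\]
For $B\neq\varnothing$ we use \eqref{corner2}. For $B=\varnothing$, note that $\av{|f_\omega|}_{\widehat R}\leq f_\omega^*$ on $\widehat R$, and that at least half of $\widehat R$ lies outside $U$. Thus
\[
\av{|f_\omega|}_{\widehat R}\leq\av{h_\omega}_R,\qquad\text{where }h_\omega=2M_{\rm s}(f_\omega^*\chi_{U^c}),
\]
and \eqref{corner2} applies to $h_\omega$. After averaging in $\omega$, the corners contribute at most a constant times
\[
|U|+\Ex\int\Phi_{k-1}(|f_\omega|)+\Ex\int\Phi_{k-1}(h_\omega).
\]
The middle term is $\lesssim A$ by \eqref{growth}, with $t=F$ and $a=|f_\omega|/F$. The last term is $\lesssim\Ex\|h_\omega\|_2^2\lesssim\int_{U^c}(F^*)^2$. Since $F^*\leq1$ on $U^c$, this is $\lesssim A$ by \eqref{aux}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
We may assume that $\Omega\neq0$. Let $\Omega_1=\Omega\chi_{\{|\Omega|\leq2\}}$, and $\Omega_m=\Omega\chi_{\{2^{m-1}<|\Omega|\leq2^m\}}$ for $m\geq2$. Then $\sum m^k\|\Omega_m\|_1\lesssim1$ and $\|\Omega_m\|_2\lesssim2^{m/2}$. Hence
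\begin{equation}\label{omega}
\sum_mm^k\|\Omega_m\|_{(m)}\lesssim1.
\end{equation}
Operators in different variables commute, so \eqref{factor} gives
\[
T_\Omega^\eps f=\sum_{B\subset[k]}T_Bf,\qquad
T_Bf=\sum_m\Big(\prod_{\ell\notin B}\cH_{N_m}^\ell\Big)\Big(\prod_{\ell\in B}\cL_{N_m}^\ell\Big)(f\otimes\Omega_m).
\]
These series converge in $L^2$, because only finitely many $\eps_j^\ell$ are nonzero. For $\nu\in\{1,\ldots,2N_m\}^B$ and $\theta\in\prod_{\ell\in B}\Sigma_\ell$, put
\[
L^B_{m,\nu,\theta}=\prod_{\ell\in B}L^\ell_{N_m,\nu_\ell,\theta_\ell}.
\]

\smallskip
\emph{The case $|B|=a<k$.} Let $G=(G_m)$, where $G_m=\prod_{\ell\in B}\cL_{N_m}^\ell(f\otimes\Omega_m)$. By \eqref{residue},
\[
\|G(x)\|_{Y_{k-a}}\leq\sum_m\sum_\nu\int m^{k-a}\|\Omega_m(\theta,\cdot)\|_{(m)}\,|L^B_{m,\nu,\theta}f(x)|\,d\sigma(\theta).
\]
There are $(2N_m)^a$ values of $\nu$. So, by \eqref{norms} and \eqref{omega}, the right side is an integral of $|L^B_{m,\nu,\theta}f(x)|$ against a measure of total mass $\lesssim1$. Since $k-1-a\geq0$, Jensen's inequality applies. Together with Lemma \ref{low}(a) and $a$ applications of Lemma \ref{modular}, it gives
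\[
\int\Phi_{k-1-a}(\|G\|_{Y_{k-a}})\lesssim\sup_{m,\nu,\theta}\int\Phi_{k-1-a}(|L^B_{m,\nu,\theta}f|)\lesssim\int\Phi_{k-1}(|f|).
\]
Now apply Proposition \ref{high} and Lemma \ref{modular} in each of the remaining $k-a$ variables. Each application lowers the indices of $Y$ and $\Phi$ by one. At the end, the $Y_0$ norm dominates $|T_Bf|$. Thus
\begin{equation}\label{case1}
\int_\GG\min\{|T_Bf|,1\}^2\lesssim\int_\GG\Phi_{k-1}(|f|).
\end{equation}

\smallskip
\emph{The case $B=[k]$.} Let $\Xi$ be the set of pairs $\omega=(m,\nu)$ with $\Omega_m\neq0$ and $\nu\in\{1,\ldots,2N_m\}^k$. Give $(m,\nu)$ the probability $\|\Omega_m\|_1/A$, where
\[
A=\sum_m(2N_m)^k\|\Omega_m\|_1\lesssim1,
\]
and attach to it the grid $Z_\ell=\nu_\ell+N_m+2N_m\Z$. Let $E$ be the set given by Proposition \ref{stop} with $f_\omega=f$ for all $\omega$. Put $E^*=\{\cM^1\cdots\cM^k\chi_E>c\}$, with a small constant $c$, so that $|E^*|\lesssim|E|$.

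Fix $\omega=(m,\nu)$ and $\theta\in\bS$. For $j\in\nu+2N_m\Z^k$, let $\mathcal R_j$ be the family of rectangles with $j(I_\ell)=j_\ell-N_m$ for all $\ell$, and let $\kappa_j^\theta=\bigotimes_\ell\kappa_{j_\ell}^{\theta_\ell}$. Then
\[
L^{[k]}_{m,\nu,\theta}f=\sum_j\eps_{j_1}^1\cdots\eps_{j_k}^k\Big(\sum_{R\in\mathcal R_j}c_R(f)\chi_R\Big)*\kappa_j^\theta.
\]
For $R\in\mathcal R_j$, the function $\chi_R*\kappa_j^\theta$ is supported in a product of balls that contains $\widehat R$ and has measure $\lesssim|\widehat R|$. It therefore vanishes off $E^*$ if $\widehat R\subset E$.

So, off $E^*$, the function $L^{[k]}_{m,\nu,\theta}f$ agrees with the sum $u_{\omega,\theta}$ obtained by keeping only the rectangles with $\widehat R\not\subset E$. Apply Lemma \ref{low}(b) to this sum in $x_1$. Then apply it in $x_2$, with values in $\ell^2$ indexed by $j_1$, and continue in this way. After $k$ steps we obtain
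\[
\int_\GG\Phi_0(|u_{\omega,\theta}|)\lesssim\int_\GG\Phi_0(\cS_\omega^Ef).
\]
By \eqref{residue}, off $E^*$ we have
\[
|T_{[k]}f|\leq A\,\Ex\int_{\bS}\frac{|\Omega_m(\theta)|}{\|\Omega_m\|_1}\,|u_{\omega,\theta}|\,d\sigma(\theta).
\]
Jensen's inequality and Proposition \ref{stop} now give
\begin{equation}\label{case2}
|E^*|+\int_{\GG\setminus E^*}\Phi_0(|T_{[k]}f|)\lesssim\int_\GG\Phi_{k-1}(|f|).
\end{equation}

If $|T_\Omega^\eps f(x)|>1$, then $|T_Bf(x)|>2^{-k}$ for some $B$. Thus \eqref{case1}, \eqref{case2} and Chebyshev's inequality prove Proposition \ref{key}, and with it Theorem \ref{main}.\qed

\subsection{Sharpness}\label{sharp}
Let $\Omega\neq0$ be any integrable function satisfying \eqref{cancel}, and let $f\in C_c^\infty(\GG)$ have integral one. For $j\in\Z^k$ put $v_j=2^{\sum_\ell j_\ell\QQ_\ell}$. As $\min_\ell j_\ell\to\infty$, the functions
\[
x\mapsto v_j\,T_\Omega f(2^{j_1}\circ x_1,\ldots,2^{j_k}\circ x_k)
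\]
converge to $K$ in $L^1$ of the product of the unit annuli, since they are convolutions of $K$ with an approximate identity. So, when all $j_\ell$ are large, $|T_\Omega f|>c_\Omega/v_j$ on a subset of $\prod_\ell\{2^{j_\ell}\leq\rho_\ell<2^{j_\ell+1}\}$ of measure at least $c_\Omega v_j$. Summing over those $j$ for which $v_j$ is at most $c_\Omega/\lambda$ and comparable to it, we get
\[
|\{|T_\Omega f|>\lambda\}|\geq c_\Omega'\,\lambda^{-1}\log^{k-1}(1/\lambda)
\]
for small $\lambda$. Hence the power $k-1$ cannot be lowered for any nonzero kernel.

For the power $k$, take $\HH_\ell=\R^2$ with its Euclidean structure, and let $\Omega=\Theta\otimes\cdots\otimes\Theta$, where
\[
\Theta(\cos t,\sin t)=\delta^{-1}\big(\chi_{\{|\cos t|<\delta\}}-\chi_{\{|\sin t|<\delta\}}\big).
\]
Since $\Theta$ is even, the multiplier of $T_\Theta$ is a constant times $\int\Theta(\theta)\log|\theta\cdot\xi|\,d\sigma(\theta)$. This is continuous on the circle and has modulus $\approx\log(1/\delta)$ at $\xi=(1,0)$. Testing on modulated bump functions shows that the weak type $(2,2)$ norm of $T_\Omega$ is $\gtrsim\log^k(1/\delta)$. On the other hand, $\|\Omega\|_{L(\log L)^a}\approx\log^a(1/\delta)$. Since \eqref{endpoint} implies weak type $(2,2)$, it fails if $L(\log L)^k$ is replaced by $L(\log L)^a$ with $0\leq a<k$. This obstruction is already present in the $L^2$ theory; compare \cite{AAP}.

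\section{Application: the rough strong maximal operator}\label{maximal}

\begin{proof}[Proof of Theorem \ref{main2}]
We argue by induction on $k$. By homogeneity and monotone convergence, we may assume that $\Omega\geq0$, $\|\Omega\|_{L(\log L)^k}\leq1$, $\lambda=1$ and $0\leq f\in L^2$. Decomposing balls into annuli gives
\[
M_\Omega f\lesssim\sup_{j\in\Z^k}\int_{\bS}\Omega(\theta)\,f*\big(\mu_{j_1}^{\theta_1}\otimes\cdots\otimes\mu_{j_k}^{\theta_k}\big)\,d\sigma(\theta).
\]
Let $t_j=\cT_{j_1}^1\cdots\cT_{j_k}^k(f\otimes\Omega)$. For $B\subset[k]$, let $\Omega^B$ be the average of $\Omega$ over the variables outside $B$. Expand $\kappa=\mu-\bar\mu$ in each variable of $t_j$, and use $f*\bar\mu_j\lesssim\cM f$. This yields
\begin{equation}\label{maxsplit}
M_\Omega f\lesssim\sup_j|t_j|+\sum_{B\subsetneq[k]}M_{\Omega^B}\Big(\prod_{\ell\notin B}\cM^\ell f\Big).
\end{equation}
Here $M_{\Omega^B}$ acts in the variables in $B$, and is multiplication by $\|\Omega\|_1$ if $B=\varnothing$.

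By Jensen's inequality, $\|\Omega^B\|_{L(\log L)^{|B|}}\lesssim1$. By the induction hypothesis, or trivially if $B=\varnothing$, the set where the term indexed by $B$ exceeds a fixed constant has measure
\[
\lesssim\int\Phi_{|B|-1}\Big(\prod_{\ell\notin B}\cM^\ell f\Big)\lesssim\int\Phi_{k-1}(f).
\]
The last step follows from Lemma \ref{modular}.

For the first term in \eqref{maxsplit}, restrict $j$ to a finite box $[-L,L]^k$. Let $\eps_i^\ell$, $|i|\leq L$, be independent random signs, so that $T_\Omega^\eps f=\sum_j\eps_{j_1}^1\cdots\eps_{j_k}^kt_j$. For a given $j$, the function $t_j$ is the average of $\eps_{j_1}^1\cdots\eps_{j_k}^kT_\Omega^\eps f$ over the $2^k$ choices of these $k$ signs, with the other signs held fixed. Hence, if $|t_j(x)|>1$ for some $j$, then $|T_\Omega^\eps f(x)|>1$ with probability at least $2^{-k}$. By Fubini's theorem and Proposition \ref{key},
\[
\Big|\Big\{\max_{j\in[-L,L]^k}|t_j|>1\Big\}\Big|\leq2^k\sup_\eps|\{|T_\Omega^\eps f|>1\}|\lesssim\int\Phi_{k-1}(f).
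\]
Let $L\to\infty$. The constant in \eqref{maxsplit} is absorbed by rescaling $f$ and using \eqref{growth}.
\end{proof}

\section{Weighted bounds in the bi-parameter setting: proof of Theorem \ref{main3}}\label{weights}

As in \cite{FL}, put
\begin{gather*}
[w]_{A_2}=\sup_R\av w_R\av{w^{-1}}_R,\qquad[w]_{A_\infty}=\sup_R\av w_R\exp\av{\log w^{-1}}_R,\\
(w)_{A_2}=\max\{[w]_{A_\infty},[w^{-1}]_{A_\infty}\}\leq[w]_{A_2}.
\end{gather*}
Here $R$ ranges over balls on $\HH$, and over products of balls on $\HH_1\times\HH_2$. By Lebesgue's differentiation theorem, the characteristics of almost every one-variable slice of a product weight are bounded by those of the weight.

We use two known facts on a single group. First, the sharp reverse H\"older inequality \cite{HPR} gives
\begin{equation}\label{RH}
[w^{1+\delta}]_{A_2}\lesssim[w]_{A_2}^{1+\delta},\qquad\delta=c_0/(w)_{A_2},
\end{equation}
for a constant $c_0\in(0,1)$. Second, let $X$ be a Banach space, and let $\cU:L^2(\HH;X)\to L^2(\HH)$ be convolution with an $X^*$-valued kernel $\Psi$. Suppose that $\|\Psi(x)\|\leq A\rho(x)^{-\QQ}$ and that, for $\rho(h)/\rho(x)$ smaller than a fixed constant,
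\[
\|\Psi(hx)-\Psi(x)\|+\|\Psi(xh)-\Psi(x)\|\leq\varpi\big(\rho(h)/\rho(x)\big)\rho(x)^{-\QQ},
\]
where $\varpi$ is nondecreasing and subadditive with $\varpi(0)=0$. Then \cite[Theorem 6.1]{Lo} gives
\begin{equation}\label{A2}
\|\cU\|_{L^2(w;X)\to L^2(w)}\lesssim\Big(\|\cU\|_{L^2(X)\to L^2}+A+\int_0^1\varpi(t)\frac{dt}t\Big)[w]_{A_2}.
\end{equation}

The next lemma applies the scheme of Hyt\"onen--Roncal--Tapiola \cite{HRT}, as adapted in \cite{FL}, to the operator $\cT$.

\begin{lemma}\label{oneweight}
Let $w\in A_2(\HH)$ and $c\,(w)_{A_2}\leq q<\infty$, where $c\geq2$ is a sufficiently large constant. Then
\[
\|\cT\|_{L^2(w;L^q(\Sigma))\to L^2(w)}\lesssim[w]_{A_2}(w)_{A_2}.
\]
\end{lemma}

\begin{proof}
Let $\cU_NG=\sum_j\eps_j(\cT_jG)*\phi_{2^{j-N}}$. Then
\[
\cT=\cU_1+\sum_{N=1,2,4,\ldots}(\cU_{2N}-\cU_N).
\]
Let $\mathcal V_j$ be the $j$-th summand of $\cU_{2N}-\cU_N$, as an operator from $L^2(\HH\times\Sigma)$ to $L^2(\HH)$. By \eqref{t3}, $\|\mathcal V_j\|\lesssim2^{-\gamma N}$. For each $\theta$, its kernel has integral zero and bounded $L^1$ norm, and satisfies \eqref{holder} with $t=2^{-2N}$. Hence
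\[
\|\mathcal V_i^*\mathcal V_j\|+\|\mathcal V_i\mathcal V_j^*\|\lesssim\min\{2^{-2\gamma N},2^{CN-\alpha_1|i-j|}\}.
\]
The Cotlar--Stein lemma gives $\|\cU_{2N}-\cU_N\|\lesssim N2^{-\gamma N}$, and likewise $\|\cU_1\|\lesssim1$. Since $q\geq2$, the same bounds hold on $L^2(\HH;L^q(\Sigma))$.

By H\"older's inequality,
\[
|K_j[\Theta]*\phi_{2^{j-N}}(x)|\lesssim2^{N\QQ/q}2^{-j\QQ}\|\Theta\|_q\,\chi_{B(0,C2^j)}(x).
\]
Sum this bound and \eqref{holder} over the $j$ with $2^j\gtrsim\rho(x)$. The $L^q(\Sigma)^*$-valued kernel of $\cU_N$ then satisfies the hypotheses of \eqref{A2}, with
\[
A=C2^{N\QQ/q},\qquad\varpi(t)=C2^{N\QQ/q}\min\{1,2^{CN}t^{\min\{\alpha_1,1\}}\}.
\]
The Dini integral is $\lesssim N2^{N\QQ/q}$. In particular, the norm of $\cU_1$ with weight $w$ is $\lesssim[w]_{A_2}$.

Apply \eqref{A2} to $\cU_{2N}-\cU_N$ with the weight $w^{1+\delta}$ from \eqref{RH}. Then interpolate with the unweighted bound, with change of measure \cite{SW}. The scalar interpolation theorem suffices, since we may write $G=gG_0$ with $g$ scalar and $\|G_0(x)\|_q=1$, and fix $G_0$. We obtain
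\[
\|\cU_{2N}-\cU_N\|_{L^2(w;L^q)\to L^2(w)}\lesssim N2^{2N\QQ/q}2^{-\gamma\delta N/2}[w]_{A_2}.
\]
If $q\geq8\QQ/(\gamma\delta)$, the sum over dyadic $N$ is $\lesssim\delta^{-1}[w]_{A_2}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Since $\bS$ is a probability space, we may assume that $q<\infty$. On a single group, let
\[
\mathcal Wf(x,\theta)=\sum_j\eps_j\,f*\kappa_j^\theta(x).
\]
Inversion preserves $\sigma$ and carries $\kappa_j^\theta$ to $\kappa_j^{\theta^{-1}}$. Hence $\mathcal Wf(x,\theta)=\cT^*f(x,\theta^{-1})$. Lemma \ref{oneweight} for the weight $w^{-1}$ gives, by duality,
\[
\|\mathcal W\|_{L^2(w)\to L^2(w;L^{q'}(\Sigma))}\lesssim[w]_{A_2}(w)_{A_2}.
\]
On $\HH_1\times\HH_2$, the factorization \eqref{factor} reads
\[
T_\Omega^\eps f=\cT^1G,\qquad G(x,\theta_1)=\int_{\Sigma_2}\Omega(\theta_1,\theta_2)\,\mathcal W^2f(x,\theta_2)\,d\sigma_2(\theta_2).
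\]
By H\"older's inequality, $\|G(x,\cdot)\|_q\leq\|\Omega\|_q\|\mathcal W^2f(x,\cdot)\|_{q'}$. Apply the bound for $\cT^1$ with $x_2$ fixed, and then the bound for $\mathcal W^2$ with $x_1$ fixed. This gives
\[
\|T_\Omega^\eps f\|_{L^2(w)}\lesssim\|\Omega\|_q[w]_{A_2}^2(w)_{A_2}^2\|f\|_{L^2(w)}.
\]
The truncations are removed by Fatou's lemma, as after Proposition \ref{key}.
\end{proof}

\end{document}
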